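\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
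\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\End}{End}

\title{Singular Ends of the Moduli Space of $\mathrm{SL}(n,\C)$-Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every stable Higgs bundle $(E,\varphi)$ with reduced spectral curve, we glue approximate solutions of Hitchin's equations for $(E,t\varphi)$ that are within $O(e^{-\delta t})$ of the harmonic metrics $h_t$. The decoupled solution used in the gluing moves with $t$ in an affine space whose dimension is the total Milnor number of the spectral curve. Following this motion, we show that $h_t$ usually does not converge exponentially. For line bundles on an irreducible spectral curve the rate is exponential, at least polynomial, or exactly $1/\log t$, according to an explicit condition on the line bundle. We compute the polynomial exponent for equivalued singularities. This determines the rate for every rank two Higgs bundle with irreducible spectral curve.
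\end{abstract}

\maketitle

\section{Introduction}

This paper describes solutions of Hitchin's equations along rays $(E,t\varphi)$ whose spectral curve is reduced but may have arbitrary singularities. For smooth spectral curves, Mazzeo--Swoboda--Weiss--Witt \cite{MSWW} in rank two and Fredrickson \cite{Fre} in rank $n$ showed that the harmonic metric is exponentially close to a metric glued from local models and one fixed decoupled solution. We extend this theorem to all reduced spectral curves. The decoupled solution must then depend on $t$, through finitely many parameters. These parameters govern the speed at which the harmonic metrics converge.

\subsection{Fixed data}

Fix a compact Riemann surface $C$ of genus $g\ge2$ with a conformal metric, an integer $n\ge2$, and a holomorphic line bundle with a hermitian metric $h_{\det}$ of curvature $nF_0$. Our Higgs bundles $(E,\varphi)$ have rank $n$, determinant equal to this line bundle, and $\tr\varphi=0$. Put $\Phi=t\varphi$. A hermitian metric $h$ is a \emph{solution} if
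\begin{equation}\label{eq:Hit}
F_h+[\Phi,\Phi^{\dagger_h}]=F_0\,\mathrm{Id}.
\end{equation}
It is \emph{decoupled} if in addition $[\varphi,\varphi^{\dagger_h}]=0$, and it is then a solution for every $t$. If $(E,\varphi)$ is stable, there is a unique solution $h_t$ on $C$ with $\det h_t=h_{\det}$ \cite{Hit87,Sim88}. A change of $h_{\det}$ multiplies all solutions by the same function, so its choice is immaterial.

Given two metrics, we write $h'=he^\gamma$ if $h'(\cdot,\cdot)=h(e^\gamma\cdot,\cdot)$ with $\gamma$ self-adjoint, and we set $\dist(h,h')=|\gamma|$. Let $\pi:\Sigma\to C$ be the spectral curve, $\tS$ its normalization, and $C^\ext$ the complement of small disks around the zeros of the discriminant. When $h_t$ has a limit $h_\infty$ on $C^\ext$, we measure the rate of convergence by
\[
\eps(t)=\sup_{C^\ext}\dist(h_t,h_\infty).
\]
The notation $X\lesssim Y$ hides a constant independent of $t$. The positive constants $c,\delta,N$ may change from line to line, and $O(t^{-\infty})$ means $O(t^{-N})$ for every $N$.

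\subsection{Summary of results}

Let $(E,\varphi)$ be stable with $\Sigma$ reduced, and let $\mu$ be the sum of the Milnor numbers of the singular points of $\Sigma$. We describe $h_t$ in four steps:
\begin{itemize}
\item a conservation law singles out a $\mu$-dimensional affine space of \emph{admissible} decoupled solutions $k$ (\S\ref{sec:adm});
\item each $k$ is desingularized by local Dirichlet solutions, which gives metrics $h_t^\app(k)$ (\S\ref{sec:app});
\item a strictly monotone system of $\mu$ real equations selects one admissible solution $k_t$ (\S\ref{sec:mono});
\item $h_t$ differs from $h_t^\app(k_t)$ by $O(e^{-\delta t})$, with all derivatives (Main Theorem \ref{thm:main}).
\end{itemize}
Near an irreducible $\Sigma$, the estimate is uniform over whole Hitchin fibers and across the discriminant locus. For $\mu=0$ it is the gluing theorem of \cite{Fre}.

We then study the motion of $k_t$ when $\Sigma$ is irreducible. Suppose for simplicity that $\deg E=0$ and that the spectral sheaf is a line bundle $\mathcal L$ on $\Sigma$. Put $\mathcal N=\mathcal L^2\otimes\pi^*K_C^{1-n}$. Theorem \ref{thm:rates} gives the following rates.
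\begin{center}
\begin{tabular}{ll}
\toprule
Position of $\mathcal N$ & $\eps(t)$\\
\midrule
unitary flat on the singular curve $\Sigma$ & $O(e^{-\delta t})$\\
unitary flat on the seminormalization of $\Sigma$, but not on $\Sigma$ & $O(t^{-c})$\\
not unitary flat on the seminormalization & $\asymp1/\log t$\\
\bottomrule
\end{tabular}
\end{center}
The singularities here are arbitrary. Suppose they are \emph{equivalued}, meaning that at each one all the colliding eigenvalues differ to the same order. Then in the middle case $\eps(t)=t^{-\nu}(\log t)^{O(1)}$ for an explicit rational number $\nu$. For example, a general line bundle gives the rate $1/\log t$ if $\Sigma$ has a node, and the exponent $\nu=2/5$ if the only singularities are cusps $y^2=z^3$. Theorem \ref{thm:rates} applies in any degree, and in rank two it covers all spectral sheaves.

For arbitrary sheaves in any rank we obtain Theorem \ref{thm:sheaves} and Corollary \ref{cor:fiber}. Convergence is exponential on the whole Hitchin fiber exactly when $\Sigma$ is smooth. It is at least polynomial on the whole fiber exactly when every singularity is unibranch.

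We compare this with earlier work. Mochizuki \cite{Moc} proved convergence in rank two for all reduced spectral curves, without a rate. Mochizuki--Szab\'o \cite{MS} proved convergence in any rank for locally irreducible $\Sigma$, also without a rate. They proved exponential convergence, uniformly in families, when the spectral sheaf is pushed forward from $\tS$. They also asked whether convergence is exponential in general \cite[Q2]{MS}. He--Horn--Li \cite{HHL} answered positively for locally fiducial Higgs bundles of rank two. Our results show that the general answer is negative. The first row of the table uses the same mechanism as \cite{MS,HHL}; the other two rows and the lower bounds are the new part.

Several tools are borrowed. Dirichlet solutions as local models, and their use with symmetric pairings, come from \cite{MS,LM}. Parabolic weights that depend on $t$ and solve a matching condition appear in rank two in \cite{Moc} and for $SU(1,2)$ in \cite{Na}. Our parameters include such weights, together with coefficients of poles of higher order.

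\begin{rem}
One case is not settled. In the middle row of the table, if a singularity is not equivalued, we prove a polynomial lower bound only for generic $\mathcal L$ (in the sense of Baire) and not for each $\mathcal L$. We also make no attempt to optimize $\delta$.
\end{rem}

\section{Higgs bundles with reduced spectral curve}\label{sec:prelim}

Fix a point $b_0$ of the Hitchin base with $\Sigma_{b_0}$ reduced, and let $Z\subset C$ be the zero set of its discriminant. Choose small disjoint coordinate disks $\{|z|<2\}$ centered at the points $p\in Z$, and take $h_{\det}$ flat on them. Write $\varphi=\phi\,dz$ there, and set
\[
\bD_p=\{|z|<1\},\qquad C^\ext=C-\textstyle\bigcup\bD_p,\qquad C^\circ=C-\bigcup\{|z|\le\frac14\}.
\]
Let $\cU$ be a small neighborhood of $b_0$, over which the discriminant vanishes only in the disks $\{|z|<\frac18\}$. The unbranched covers $\Sigma^\circ\to C^\circ$ and $\Sigma^\ext\to C^\ext$ do not depend on $b\in\cU$. Put $\Gamma=\partial\Sigma^\ext$. Each point $x\in\Sigma_{b_0}$ over $Z$ determines a cluster of eigenvalues over its disk, and a part $\Gamma_x$ of $\Gamma$. The projection $e_x$ onto the corresponding summand of $E$ is a polynomial in $\phi$ with holomorphic coefficients.

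Off the discriminant, let $\Pi_1,\dots,\Pi_n$ be the eigenprojections and $L\to\Sigma$ the eigenline bundle. We identify a function $f$ on $\Sigma$ with the endomorphism $\sum f_i\Pi_i$, and we write $\Tr$ for the sum over sheets. A decoupled solution is an orthogonal sum of the eigenlines, given by a metric of curvature $F_0$ on $L$.

\subsection{Standard estimates}

Let $h$ be a solution, and put $D''=\db+\Phi$ and $D'=\partial_h+\Phi^\dagger$. We use the following facts from \cite{Don,Sim88,Sim90}; see also \cite[\S2]{Moc} and \cite[\S2.3]{MS}.
\begin{enumerate}
\item[(S1)] On a closed disk there is a unique solution with any given boundary values.
\item[(S2)] If $he^\gamma$ is also a solution, then $\Delta|\gamma|^2\gtrsim e^{-2|\gamma|}|D''\gamma|^2$. In particular $\dist(h,he^\gamma)$ obeys the maximum principle.
\item[(S3)] The linearization of \eqref{eq:Hit} is $D''D'\gamma=0$, and the corresponding variation of $h^{-1}\partial h$ is $\partial_h\gamma$. We call such $\gamma$ \emph{Jacobi fields}. Up to a constant factor, $D''D'$ is $\nabla^*\nabla$ plus a nonnegative term of order zero, and it commutes with $\dagger$. Hence $-\Delta|\gamma|\lesssim|D''D'\gamma|$.
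\item[(S4)] If the eigenvalues of $\Phi$ are bounded by $M\ge1$ on a unit disk, then $|\Phi|\lesssim M$ on any smaller disk. So $h$ has bounded geometry at scale $1/M$. Thus $|\nabla^j\gamma|\lesssim M^j\sup|\gamma|$ in the interior, if $\gamma$ is a Jacobi field or if $he^\gamma$ is a solution with $|\gamma|\lesssim1$.
\item[(S5)] A $\Phi$-invariant holomorphic line subbundle has curvature at most $F_0$.
\end{enumerate}
For a Jacobi field $\gamma$ and any section $a$ of $\End E$ over a region $R$, Stokes' theorem gives
\begin{equation}\label{eq:Stokes}
\int_R\tr(D''a\wedge D'\gamma)=\oint_{\partial R}\tr(a\,\partial_h\gamma).
\end{equation}
For $a=\gamma^\dagger$ the left side is $2i\|D'\gamma\|^2=2i\|D''\gamma^\dagger\|^2$, with the normalization $|dz|=1$.

The next lemma is the decoupling estimate of Simpson and Mochizuki \cite[\S2]{Moc}. We include the proof because we need the dependence on $\kappa$.

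\begin{lem}\label{lem:dec}
Let $h$ be a solution on the unit disk. Suppose the eigenvalues of $\Phi/dz$ are bounded by $M$ and differ pairwise by at least $d$, where $M\ge\max(1,d)$. Put $\kappa=M/d$. Then at the origin
\[
|\Pi_i-\Pi_i^\dagger|+|\partial_h\Pi_i|\lesssim M\kappa^N\exp(-c\,d\kappa^{-N}),
\]
with constants depending only on $n$.
\end{lem}

\begin{proof}
Write $\Phi=\psi\,dz$, $\Pi=\Pi_i$ and $|\Pi|^2=1+y$. As $\Pi$ has rank one, $|\Pi-\Pi^\dagger|^2=2y$ and $|[\Pi,\Pi^\dagger]|^2=2y(1+y)$. By (S4) and Lagrange interpolation, $|\Pi_j|\lesssim\kappa^{n-1}$ on the half disk. Since $\Pi_a[\psi,\Pi^\dagger]\Pi_b=(\lambda_a-\lambda_b)\Pi_a\Pi^\dagger\Pi_b$, we get $|[\Pi,\Pi^\dagger]|\lesssim d^{-1}\kappa^N|[\psi,\Pi^\dagger]|$. The Bochner inequality for the holomorphic section $\Pi$ now reads
\[
\Delta\log(1+y)\gtrsim|[\psi^\dagger,\Pi]|^2/|\Pi|^2\gtrsim d^2\kappa^{-2N}\log(1+y).
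\]
An exponential barrier bounds $y$ on the disk of radius $\frac14$. Finally $\Pi-\Pi^\dagger$ is a Jacobi field with $\partial_h(\Pi-\Pi^\dagger)=\partial_h\Pi$, so (S4) bounds the derivative.
\end{proof}

We apply the lemma on disks of radius comparable to $|z|$. For $\Phi=t\varphi$, the left side is then $O(e^{-\delta t})$ on $C^\circ$, uniformly over $\cU$. For $b=b_0$ and $c$ small, it is $O(t^{-\infty})$ down to $|z|=t^{-c}$.

\subsection{A conservation law}

Let $\nabla^h=\sum_i\Pi_i\circ(\partial_h+\db)\circ\Pi_i$. This is a connection on $L$. Its difference from the Chern connection of $h|_L$ is bounded by $|\partial_h\Pi_i|$. The two agree at any point where the eigenlines are orthogonal. For two metrics, $\alpha(h,h')=\nabla^{h'}-\nabla^h$ is a $(1,0)$-form on $\Sigma$.

\begin{lem}\label{lem:cons}
For any solution $h$, the connection $\nabla^h$ has curvature $F_0$. If $h$ is a solution on $\bD_p$, then in a holomorphic frame each form $\tr(\phi^jh^{-1}\partial h)$ is holomorphic on $\bD_p$.
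\end{lem}

\begin{proof}
If $f$ is a holomorphic endomorphism commuting with $\varphi$, then $\tr(f[\Phi,\Phi^\dagger])=0$. Hence $\db\tr(fh^{-1}\partial h)=\tr(fF_h)=F_0\tr f$. Take $f=\Pi_i$ and $f=\phi^j$.
\end{proof}

So for two solutions on $\bD_p$, the form $\alpha(h,h')$ is holomorphic, and the traces $\Tr(\phi^j\alpha)$ extend holomorphically to $\bD_p$. When $b=b_0$, inverting the Vandermonde matrix shows that any such $\alpha$ is meromorphic on the normalization, with poles of bounded order.

\section{Admissible configurations}\label{sec:adm}

Let $\Omega_b$ be the space of holomorphic $1$-forms $\alpha$ on $\Sigma^\circ$ such that every $\Tr(\varphi^j\alpha)$ extends holomorphically to $C$. Taking $0\le j<n$ identifies $\Omega_b$ with $\bigoplus_{j=1}^nH^0(C,K_C^j)$. Thus $\Omega_b$ varies continuously with $b$, and its dimension is the arithmetic genus $p_a=n^2(g-1)+1$. Put
\[
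V=\{v:\Sigma^\circ\to\R\;:\;\partial v\in\Omega_b,\ \Tr v=0\},\qquad\|v\|=\sup_{\Sigma^\circ}|v|.
\]
If $\partial v\in\Omega_b$, then $\Tr v$ is automatically constant, because a holomorphic $1$-form on $C$ with imaginary periods vanishes.

\begin{defn}
A decoupled solution $k$ on $C^\circ$ with $\det k=h_{\det}$ is \emph{admissible} if, in a holomorphic frame over each $\bD_p$, all the forms $\tr(\phi^jk^{-1}\partial k)$ extend holomorphically to $\bD_p$.
\end{defn}

By Lemma \ref{lem:cons}, this says that $\alpha(h,k)\in\Omega_b$ for one, hence any, solution $h$ on $C$. If $k$ is admissible, then the admissible solutions are exactly the metrics $ke^v$ with $v\in V$. When $b=b_0$ they extend to decoupled solutions on $C-Z$.

\begin{lem}\label{lem:per}
Let $W\subset H^1(\Sigma^\circ,\R)$ consist of the classes that vanish on every cycle $\Gamma_x$. If $\cU$ is small, the map $\alpha\mapsto[\re\alpha]$ sends $\Omega_b$ onto $W$ and has a uniformly bounded right inverse. Moreover $\dim V$ is the total Milnor number $\mu$ of $\Sigma_{b_0}$.
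\end{lem}

\begin{proof}
The image lies in $W$ because $\oint_{\Gamma_x}\alpha=\oint_{\partial\bD_p}\Tr(e_x\alpha)=0$. At $b_0$, each class in $W$ is the real part of a meromorphic form on $\tS$ with simple poles over $Z$, whose residues sum to zero over each $x$. Such a form lies in $\Omega_{b_0}$. So the map is onto at $b_0$, and therefore uniformly onto nearby.

Suppose $\tS$ has $r$ components and total genus $\tilde g$. Let $r_x$ be the number of branches at $x$ and $\delta_x$ the delta invariant. Then $\dim W=2\tilde g+\sum(r_x-1)-(r-1)$ and $p_a=\tilde g+\sum\delta_x-(r-1)$. Hence
\[
\dim V=2p_a-\dim W+(r-1)=\textstyle\sum(2\delta_x-r_x+1),
\]
which is $\mu$ by Milnor's formula.
\end{proof}

\begin{prop}\label{prop:ab}
For each $t\ge1$ there is an admissible $k$ with $\dist(h_t,k)\lesssim e^{-\delta t}$ on $C^\circ$. The constants are uniform over $\cU$.
\end{prop}

\begin{proof}
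Let $k'$ be the orthogonal sum of the restrictions of $h_t$ to the eigenlines, and write $\nabla^{h_t}=\nabla^{k'}+a$. By Lemma \ref{lem:dec}, both $\dist(h_t,k')$ and $a$ are $O(e^{-\delta t})$. Both connections have imaginary curvature, so $\re a$ is closed.

The connection induced by $\nabla^{h_t}$ on $\det(e_xE)$ extends to a flat connection on $\bD_p$, by Lemma \ref{lem:cons}. Its holonomy around $\partial\bD_p$ is therefore trivial. Since $\nabla^{k'}$ is unitary, this gives $\oint_{\Gamma_x}\re a=0$, so $[\re a]\in W$.

By Lemma \ref{lem:per} there are $\alpha\in\Omega_b$ and a real function $u$, both $O(e^{-\delta t})$, with $\partial u=a+\alpha$. The metric $k=k'e^u$ has $\nabla^k=\nabla^{h_t}+\alpha$, so it is a decoupled solution with $\alpha(h_t,k)\in\Omega_b$. Finally, $\partial\log(\det k/h_{\det})=\Tr\alpha$ is holomorphic on $C$ with imaginary periods. So $\det k/h_{\det}$ is a constant $1+O(e^{-\delta t})$, and we rescale $k$ to remove it.
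\end{proof}

\section{A family of approximate solutions}\label{sec:app}

For admissible $k$, let $H_t(k)$ be the solution on $\bigcup\bD_p$ with boundary values $k$. Its determinant is $h_{\det}$. Fix a cutoff function $\chi(|z|)$ equal to $1$ for $|z|\le\frac12$ and to $0$ for $|z|\ge\frac34$.

\begin{defn}
The \emph{approximate solution} $h_t^\app(k)$ equals $H_t(k)$ where $|z|\le\frac12$, and equals $k$ outside the disks $|z|\le\frac34$. In between it equals $ke^{\chi\gamma}$, where $H_t(k)=ke^\gamma$.
\end{defn}

The metrics $k$ and $H_t(k)$ agree on $\partial\bD_p$, but their normal derivatives need not. For a local section $e$ of $L$, define a function on $\Gamma$ by
\[
J_t(k)=\partial_r\log\bigl(|e|^2_{H_t(k)}/|e|^2_k\bigr)\big|_{r=1},\qquad z=re^{i\theta}.
\]

\begin{defn}
The \emph{matching equation} for $k$ is the system of $\mu$ real equations
\begin{equation}\label{eq:match}
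\langle J_t(k),v\rangle:=\int_\Gamma J_t(k)\,v\,d\theta=0\qquad\text{for all }v\in V.
\end{equation}
\end{defn}

It involves only the local Dirichlet problems and the space $V$, which depends only on $\Sigma$.

\begin{lem}\label{lem:J}
The function $J_t(k)$ depends continuously on $k$. For the metric $k$ of Proposition \ref{prop:ab}, $|J_t(k)|\lesssim e^{-\delta t}$ uniformly over $\cU$.
\end{lem}

\begin{proof}
Let $\alpha=\alpha(k,H_t(k))$, which is holomorphic over $\frac14<|z|<1$. On $\Gamma$ the eigenlines are orthogonal and the two metrics agree, so
\begin{equation}\label{eq:Jalpha}
\alpha=\tfrac12J_t(k)\,dz/z\quad\text{on }\Gamma.
\end{equation}
Thus $z\alpha/dz$ is real on $\Gamma$. By Schwarz reflection and the maximum principle, it is bounded on $\Gamma$ by its supremum over $|z|=\frac12$. The same holds for the difference of two such functions. By (S2) and (S4), the values over $|z|=\frac12$ depend continuously on $k$. For the metric of Proposition \ref{prop:ab}, (S2) shows that $H_t(k)$ is exponentially close to $h_t$, and hence to $k$. Then (S4) bounds $\alpha$ over $|z|=\frac12$.
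\end{proof}

\section{Properties of the matching equation}\label{sec:mono}

\begin{lem}\label{lem:mono}
Let $v\in V$ and $H_t(ke^v)=H_t(k)e^\gamma$. Then
\[
\langle J_t(ke^v)-J_t(k),v\rangle=\int_{\Sigma^\ext}|dv|^2+\frac12\int_{\bigcup\bD_p}\Delta|\gamma|^2.
\]
If $(E,\varphi)$ is stable and $v\ne0$, this is positive.
\end{lem}

\begin{proof}
On the boundary $\gamma=v$ is diagonal in an orthogonal eigenbasis. So there
\[
\tfrac12\partial_r|\gamma|^2=\tr(\gamma\,e^{-\gamma}\nabla_re^\gamma)=\Tr\bigl(v\,(J_t(ke^v)-J_t(k)+\partial_rv)\bigr).
\]
Integrate, and use $\int_\Gamma v\,\partial_rv\,d\theta=-\int_{\Sigma^\ext}|dv|^2$. Extend $\gamma$ to $C$ by $v$. If the right side of the identity vanishes, then $D''\gamma=0$ by (S2). As $\gamma$ is trace-free, stability gives $\gamma=0$.
\end{proof}

For irreducible curves the first term controls $\|v\|^2$. For reducible curves we must use the second term as well, and this requires a bound on the growth of $h_t$.

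Fix a stable $(E,\varphi)$ over $b_0$. Extend $L$ to a line subbundle of the pullback of $E$ to $\tS$, and put $\ell_t=\log(h_t|_L/h_1|_L)$. Let $\bar\ell_j$ be the mean of $\ell_t$ on the component $\Sigma_j$ of $\tS$, with respect to a fixed smooth metric.

\begin{prop}\label{prop:growth}\leavevmode
\begin{enumerate}
\item[(a)] On $\Sigma_j$ we have $\ell_t\le\bar\ell_j+O(1)$, and $\ell_t=\bar\ell_j+O(1)$ over $C^\ext$. In any coordinate disk on $\tS$, $\int_{|w|<\varrho}|d\ell_t|\lesssim\varrho$.
\item[(b)] We have $t^{-N}h_1\lesssim h_t\lesssim t^Nh_1$ on $C$. If $\Sigma$ is irreducible, then $\bar\ell_1=O(1)$ and $N$ depends only on $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By (S5), $\Delta\ell_t$ is uniformly bounded below. Its integral is zero, so it is bounded in $L^1$. Green's representation gives the upper bound, the gradient bound, and $\|\ell_t-\bar\ell_j\|_{L^1}\lesssim1$. On $\Sigma^\circ$, Proposition \ref{prop:ab} shows that $\ell_t$ is within $O(1)$ of a function whose Laplacian does not depend on $t$. This gives the bound over $C^\ext$.

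(b) Since $\det h_t$ is fixed, a weighted average of the $\bar\ell_j$ is $O(1)$. Let $S$ be a set of components, and let $E_S\subset E$ be the invariant subbundle spanned by their eigenlines. Put $m=\max_{j\in S}\bar\ell_j$. A holomorphic section $e$ of $E_S$ near $p$ is a sum of eigenvectors of $h_1$-norm $O(|z|^{-N})$. So $|e|^2_{h_t}\lesssim e^m|z|^{-2N}$ by (a). By (S4), $\log|e|^2_{h_t}+O(t^2)|z|^2$ is subharmonic, so we may replace $|z|$ by $\max(|z|,1/t)$ in this bound. Thus $h_t\lesssim t^Ne^mh_1$ on $E_S$. The same argument for $E^*$ gives $h_t\gtrsim t^{-N}e^{m'}h_1$ on $E/E_S$, where $m'=\min_{j\notin S}\bar\ell_j$. Taking $S$ to be everything, and then empty, settles the irreducible case.

In general, let $S$ be proper and nonempty. Let $B_t\in\Omega^1(\operatorname{Hom}(E/E_S,E_S))$ be the off-diagonal block of $D''$ in the $h_t$-orthogonal splitting. The off-diagonal block of \eqref{eq:Hit} says that $(D'')^*B_t=0$. So $B_t$ has the least norm in its extension class. Comparison with a fixed smooth splitting gives $\|B_t\|^2\lesssim t^Ne^{m-m'}$. By the Chern--Weil formula and stability, $\|B_t\|^2$ is a positive constant. Hence $m'-m\le N\log t+O(1)$. This bounds the gaps between consecutive $\bar\ell_j$, so each is $O(1+\log t)$, and (b) follows.
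\end{proof}

The argument for $E_S$ also applies to a solution on a disk whose boundary values are bounded above and below. There (S5) and the maximum principle replace (a).

\begin{prop}\label{prop:coer}
Let $(E,\varphi)$ be stable over $\cU$, and let $k$ be as in Proposition \ref{prop:ab}. For $\|v\|\le1$,
\[
\langle J_t(ke^v)-J_t(k),v\rangle\gtrsim t^{-N}\|v\|^2.
\]
If $\Sigma_{b_0}$ is irreducible, this holds with $N=0$, uniformly over $\cU$.
\end{prop}

\begin{proof}
If $\Sigma_{b_0}$ is irreducible, then $\Sigma^\ext$ is connected. So $\int_{\Sigma^\ext}|dv|^2\gtrsim\|v\|^2$ on the continuous family of finite-dimensional spaces $V$.

In general, extend $\gamma$ by $v$ as before. By (S2), the left side dominates $\int_C|D''\gamma|^2$, computed in a metric at bounded distance from $h_t$. By Proposition \ref{prop:growth}(b), applied at the base point of $(E,\varphi)$, this dominates $t^{-N}(\|\db\gamma\|^2_{h_1}+\|[\varphi,\gamma]\|^2_{h_1})$. A stable Higgs bundle has no trace-free endomorphisms, so the last expression dominates $t^{-N}\|\gamma\|^2_{L^2}\gtrsim t^{-N}\|v\|^2$.
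\end{proof}

\section{Comparison with the harmonic metric}

\begin{mainthm}\label{thm:main}
Let $\Sigma_{b_0}$ be reduced, with total Milnor number $\mu$. There are a neighborhood $\cU$ of $b_0$ and constants $\delta,A_0,A_1,\ldots>0$ with the following property. For every stable $(E,\varphi)$ over $\cU$, the admissible solutions form an affine space of dimension $\mu$. For $t\ge t_0$, exactly one of them, $k_t$, satisfies the matching equation \eqref{eq:match}, and
\[
h_t=h_t^\app(k_t)\,e^{\gamma_t}\qquad\text{with}\qquad\sup_C|\nabla^j\gamma_t|\le A_je^{-\delta t}\quad\text{for all }j\ge0.
\]
Norms and derivatives are those of $h_t$. If $\Sigma_{b_0}$ is irreducible, then $t_0$ too is independent of $(E,\varphi)$.
\end{mainthm}

\begin{proof}
The first claim follows from Lemma \ref{lem:per} and Proposition \ref{prop:ab}. Let $k$ be as in that proposition. By Lemma \ref{lem:J} and Proposition \ref{prop:coer}, we have $\langle J_t(ke^v),v\rangle>0$ on the sphere $\|v\|=e^{-\delta t/2}$, once $t\ge t_0$. By Brouwer's theorem, the continuous map $v\mapsto J_t(ke^v)\in V^*$ has a zero inside this sphere. It has no other zero, by Lemma \ref{lem:mono}.

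The resulting $k_t$ is exponentially close to $h_t$ on $C^\circ$. By (S2), $H_t(k_t)$ is exponentially close to $h_t$ on the disks. All three metrics are solutions, so (S4) bounds their derivatives at the cost of powers of $t$. These are absorbed by decreasing $\delta$.
\end{proof}

\begin{rem}
If $\Sigma_{b_0}$ is smooth, then $V=0$ and $k_t$ is the limiting configuration of \cite{Fre}. The Toda models used there are solutions on the disks whose boundary values are exponentially close to $k_t$. By (S2) they are exponentially close to $H_t(k_t)$, so we recover \cite[Theorem 6.1]{Fre}. As noted in \cite{MS}, those models need a condition on ramification of order at least three. No such condition is needed here.
\end{rem}

\section{Rates of convergence for arbitrary sheaves}

From now on $b=b_0$ and $\Sigma$ is irreducible. On a branch of $\tS$ over $p$, with $z=w^K$, each $v\in V$ has the form $v^\reg+v^\sing$. Here $v^\reg$ is harmonic at $w=0$, and
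\begin{equation}\label{eq:sing}
v^\sing=a\log|z|+\sum_{0<j\le N}\re(c_jw^{-j}).
\end{equation}
An element of $V$ without singularities is constant, hence zero. So $\|v\|$ is comparable to the largest of the coefficients $|a|,|c_j|$.

Let $f$ be a holomorphic function on the part of $\tS$ over a disk around $p$, with $\Tr f=0$. For $\tau\in\C$, glue $E|_{\bD_p}$ to $E|_{C-p}$ by $e^{\tau f}$. This gives a Higgs bundle $E_\tau$ in the same Hitchin fiber, whose spectral sheaf is a twist of that of $E$ by a line bundle. We can choose $f$ to have a pole as an endomorphism of $E$, for some $p$, unless the spectral sheaf is pushed forward from $\tS$.

\begin{thm}\label{thm:sheaves}
Let $\Sigma$ be irreducible and let the spectral sheaf be arbitrary.
\begin{enumerate}
\item[(a)] If every singularity of $\Sigma$ is unibranch, then $h_t$ converges and $\eps(t)=O(t^{-c})$.
\item[(b)] Suppose $f$ has a pole as an endomorphism of $E$. Then there is $N$ such that the set of $\tau$ for which the harmonic metrics of $E_\tau$ converge with $\eps(t)=O(t^{-N})$ is meager.
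\end{enumerate}
\end{thm}

By (b), the hypothesis for exponential convergence in \cite{MS} is the weakest one that is invariant under twisting.

\begin{proof}
(a) In a holomorphic frame of $L$ on a branch, write $\nabla^{h_t}=d+\sum_ja_j(t)w^{j-1}dw$. On the annulus $\varrho<|w|<2\varrho$ with $\varrho=t^{-c}$, Lemma \ref{lem:dec} shows that this connection form is $\partial\ell_t+O(1)$. Integrating over the annulus and using Proposition \ref{prop:growth}(a), we get $|a_{-j}(t)|\lesssim\varrho^j$ for $j>0$.

For $t'\ge t$ write $k_{t'}=k_te^v$, so that $\partial v=\alpha(h_t,h_{t'})+O(e^{-\delta t})$ in $\Omega_{b_0}$. The coefficients $c_j$ of $v$ are then $O(t^{-c})$. The coefficients $a$ vanish, because $\oint_{\Gamma_x}\partial v=0$ and each $x$ has one branch. Hence $\|v\|\lesssim t^{-c}$, and the Main Theorem finishes the proof.

(b) The harmonic metric of $(E_\tau,t\varphi)$ is a pair of metrics $h^{\rm in}$ on $E|_{\bD_p}$ and $h^{\rm out}$ on $E|_{C-p}$, related by $e^{\tau f}$. By stability and the implicit function theorem, it is smooth in $\tau$. Put
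\[
m_t(\tau)=\oint_{\partial\bD_p}\tr\bigl(f\,(h^{\rm in})^{-1}\partial h^{\rm in}\bigr).
\]
The sections $\gamma^\bullet=(h^\bullet)^{-1}\partial_{\bar\tau}h^\bullet$ are Jacobi fields, and $\gamma^{\rm in}-\gamma^{\rm out}=f^\dagger$. Since $D''f=0$, the form $\eta_t=D''(\gamma^\bullet)^\dagger$ is globally defined. Applying \eqref{eq:Stokes} inside and outside $\bD_p$ gives
\begin{equation}\label{eq:dbarm}
\partial_{\bar\tau}m_t=2i\|\eta_t\|^2.
\end{equation}
It also gives $\|\eta_t\|\le\|D''a\|$ for any pair of sections with $a^{\rm in}-a^{\rm out}=f$. Take $a^{\rm in}=\chi f$ and $a^{\rm out}=(\chi-1)f$, where $\chi$ rises linearly in $\log|z|$ from $0$ at $|z|=t^{-c}$ to $1$ at $|z|=\frac12$. By Lemma \ref{lem:dec}, $\|\eta_t\|^2\lesssim1/\log t$ uniformly in $\tau$.

For a lower bound, note that the forms $(\db+\varphi)a$, over all such pairs $a$, represent one class in the first cohomology of $(\End E_\tau,\db+\varphi)$. If this class were zero, we could take $a^{\rm in}$ and $a^{\rm out}$ holomorphic and commuting with $\varphi$. Then $a^{\rm out}$ would be a bounded holomorphic function on $\tS$, hence constant, and $f$ would have no pole. So the class is nonzero, and its representatives have $h_1$-norm bounded below. By Proposition \ref{prop:growth}(b), $\|\eta_t\|^2\ge c(\tau)t^{-N}$ with $c(\tau)>0$ and $N$ independent of $\tau$.

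Let $F_j$ be the closed set of $\tau$ such that $\dist(h_t,h_{t'})\le jt^{-N-1}$ on $C^\ext$ whenever $t'\ge t\ge j$. It suffices to show that $F_j$ contains no closed disk $D$. On such a disk the Main Theorem would give $k_{t'}=k_te^v$ with $\|v\|\lesssim t^{-N-1}$, and so $|m_t-m_{t'}|\lesssim t^{-N-1}$. Integrate \eqref{eq:dbarm} over $D$ and let $t'\to\infty$. We get $\int_D\|\eta_t\|^2\lesssim t^{-N-1}$, which contradicts the lower bound by Fatou's lemma.
\end{proof}

\section{Rates of convergence for line bundles}

\subsection{The limiting configuration}

In this section we assume that either the spectral sheaf is a line bundle on the irreducible curve $\Sigma$, or $n=2$. In both cases, over each (sufficiently small) disk, $(E,\varphi)$ is a direct sum of Higgs bundles
\begin{equation}\label{eq:comp}
E_x\cong\cA_x=\cO[y]/(P),\qquad\varphi=(\lambda_0(z)+z^ly)\,dz.
\end{equation}
Here $P$ is a reduced Weierstrass polynomial of degree $n_x$ whose roots $y_i$ sum to zero, and $l=0$ unless $n_x=2$. Indeed, for $n=2$ we have $\phi=z^l\psi$ with $\psi(0)\neq0$, and $\psi(0)$ is either regular nilpotent or has distinct eigenvalues. We now let $x$ index these summands. By (S1), each $H_t(k)$ splits accordingly.

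The pairing $Q(f,f')=\sum_if(y_i)f'(y_i)/P'(y_i)$ on $E_x$ is nondegenerate, and $\varphi$ is $Q$-symmetric. It defines a decoupled solution $k_Q$ on the punctured disk, by $|e|^2=|Q(e,e)|$ on eigenvectors.

Following \cite{LM,MS}, observe that the Dirichlet solution $H_t(k_Q)$ is compatible with $Q$, because its $Q$-dual solves the same Dirichlet problem. So its Chern connection preserves $Q$. Also $\Pi_i=e\,Q(e,\cdot)/Q(e,e)$ for an eigenvector $e$ on the $i$th sheet. Hence
\begin{equation}\label{eq:sym}
\alpha(k_Q,H_t(k_Q))=0,\qquad|e|^2_{H_t(k_Q)}=|\Pi_i|\,|e|^2_{k_Q}.
\end{equation}

Take any metric on $L$ equal to $k_Q$ near $Z$. Its determinant on $E$ is smooth across $Z$, so its curvature has the same integral over $\tS$ as $F_0$. Solving a Poisson equation on $\tS$, we get a unique decoupled solution $h_\infty$ with $\det h_\infty=h_{\det}$ and
\[
h_\infty=k_Qe^u\ \text{ on }E_x,\qquad u\text{ bounded and harmonic on each branch}.
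\]
It is admissible by \eqref{eq:sym}. Multiplying the generator of $E_x$ by a unit changes $u$ by an arbitrary element of $\re\cA_x$.

\begin{defn}
Let $\ord$ denote the order of vanishing in $|z|$, minimized over the branches, and put
\[
\beta_x=\sup_{f\in\cA_x}\ord(u-\re f)\in\mathbb Q_{\ge0}\cup\{\infty\}.
\]
The summand $E_x$ is \emph{equivalued} if all differences of its eigenvalues have the same order $m_x$.
\end{defn}

The ring $\cA_x$ has finite codimension in its normalization. So the supremum is attained, and we choose the generator so that $\ord u=\beta_x$. In particular $u=0$ if $\beta_x=\infty$. Summands of rank two are equivalued, as are those with $P=y^a-z^b$.

If $F_0=0$ and the spectral sheaf is a line bundle, then $h_\infty$ induces a flat metric on the pullback of $\mathcal N$ to $\tS$. Up to $\re\cA_x$, the function $u$ is the logarithm of the norm of a local generator of $\mathcal N$. So $\mathcal N$ is unitary flat on $\Sigma$ exactly when every $\beta_x=\infty$. It is unitary flat on the seminormalization exactly when every $\beta_x>0$. This gives the table in the introduction.

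\begin{thm}\label{thm:rates}
Let $\Sigma$ be irreducible, and suppose that the spectral sheaf is a line bundle or that $n=2$. Then $h_t\to h_\infty$, at the following rate.
\begin{enumerate}
\item[(a)] If every $\beta_x=\infty$, then $\eps(t)=O(e^{-\delta t})$.
\item[(b)] If every $\beta_x>0$, then $\eps(t)=O(t^{-c})$.
\item[(c)] If some $\beta_x=0$, then $\eps(t)\asymp1/\log t$.
\item[(d)] Suppose that $0<\min\beta_x<\infty$ and that the summands with $\beta_x<\infty$ are equivalued. Then for large $t$,
\[
t^{-\nu}(\log t)^{-N}\le\eps(t)\le t^{-\nu}(\log t)^N,\qquad\nu=\min_{\beta_x<\infty}\frac{2\beta_x}{1+m_x}.
\]
\end{enumerate}
\end{thm}

Write $k_t=h_\infty e^v$, where $v=v_t\in V$. By the Main Theorem, it suffices to prove the same estimates for $\|v\|$. By Proposition \ref{prop:growth}, $\|v\|\lesssim1$.

\begin{proof}[Proof of Theorem \ref{thm:rates}(a)]
Here $h_\infty=k_Q$ on the disks. By \eqref{eq:sym} and \eqref{eq:Jalpha}, $J_t(h_\infty)=0$. So $k_t=h_\infty$ for all $t$.
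\end{proof}

\subsection{A flux inequality}

On a summand $E_x$, put $U=u+v$, so that $k_t=k_Qe^U$. On each branch write $U=U^\reg+U^\sing$, with $U^\sing$ as in \eqref{eq:sing}, and put $b=U^\reg(0)$. Call $\rho\in[t^{-N},t^{-c}]$ a \emph{decoupling radius} if Lemma \ref{lem:dec} gives the bound $O(t^{-\infty})$ on $\rho/4\le|z|\le\frac34$. For small $c$, $t^{-c}$ is such a radius.

\begin{lem}\label{lem:flux}
Let $\rho$ be a decoupling radius and write $H_t(k_t)=H_t(k_Q)e^\gamma$. On $\rho/2\le|z|\le\frac12$ the metrics $H_t(k_t)$ and $H_t(k_Q)$ agree with $k_t$ and $k_Q$ up to $O(t^{-\infty})$, with derivatives. In particular $\gamma=U+O(t^{-\infty})$ there. Moreover, summing over the branches,
\begin{equation}\label{eq:flux}
\int_{|z|<\rho}|D''\gamma|^2+\sum\Bigl(a^2\log t+\sum_j|c_j|^2\rho^{-2j/K}\Bigr)\lesssim\sum|ab|+t^{-c}\sup|U^\reg|^2+O(t^{-\infty}).
\end{equation}
\end{lem}

\begin{proof}
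For $H_t(k_Q)$ the first claim follows from \eqref{eq:sym}. The form $\alpha(k_t,H_t(k_t))$ has poles of bounded order and is exponentially small on $|z|=\frac12$. So it is $O(e^{-\delta t}|z|^{-N})$ on $|z|\le\frac12$. Up to $O(t^{-\infty})$, it equals $\partial\log(|e|^2_{H_t(k_t)}/|e|^2_{k_t})$. Integrating inward from $|z|=\frac12$ proves the claim for $H_t(k_t)$, and (S4) handles derivatives.

By (S2), $|\gamma|\lesssim1$, and $\int_{|z|<\rho}|D''\gamma|^2$ is bounded by a multiple of $\oint_{|z|=\rho}\Tr(U\,r\partial_rU)\,d\theta+O(t^{-\infty})$. If $U^\reg=b+\sum\re(p_jw^j)$, one branch contributes to this integral the amount
\[
2\pi Ka(a\log\rho+b)+\pi\sum_jj\bigl(|p_j|^2\rho^{2j/K}-|c_j|^2\rho^{-2j/K}\bigr).
\]
Moving the negative terms to the left gives \eqref{eq:flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}(b) and of the upper bound in (c)]
Sum \eqref{eq:flux} over all summands and use $|b|\le|u(0)|+O(\|v\|)$. This gives
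\[
\|v\|^2\log t\lesssim\|v\|\max|u(0)|+\|v\|^2+t^{-c}.
\]
Hence $\|v\|\lesssim\max|u(0)|/\log t+t^{-c}$. If every $\beta_x>0$, then $u(0)=0$ on every branch.
\end{proof}

\subsection{The logarithmic rate}

The lower bound in (c) holds because a summand \eqref{eq:comp} cannot nearly split. The first lemma is a local form of the fact that the Hitchin section is a connected component of the real Higgs bundles \cite{Hit92}. A \emph{symmetric Higgs bundle} on a closed disk means a pair $(\db,\varphi)$ with continuous coefficients such that $Q$ is holomorphic, and $\varphi$ is holomorphic and $Q$-symmetric.

\begin{lem}\label{lem:rigid}
Consider a continuous path of symmetric Higgs bundles on $|z|\le r_0$, all with distinct eigenvalues on the boundary circle. If it starts at \eqref{eq:comp}, then it does not end at an orthogonal sum of two nonzero Higgs bundles.
\end{lem}

\begin{proof}
Locally along the path we use holomorphic frames that vary continuously on the closed disk.

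Suppose $l=0$. Consider the following property: there is a holomorphic section $e$, continuous on the closed disk, with $Q(e,\phi^je)=\delta_{j,n_x-1}$ for $0\le j<n_x$. It holds at the start with $e=1$. It implies that $e$ is a cyclic vector at every point, since the Gram matrix of the $\phi^je$ is invertible.

The property is open. For nearby Higgs bundles $e$ remains cyclic, and $Q$ differs from the standard pairing by an element $f\in\cO[\phi]$ close to $1$. We replace $e$ by $f^{-1/2}e$.

The property is also closed. On the boundary it reads $Q(\Pi_ie,\Pi_ie)=\prod_{j\ne i}(\lambda_i-\lambda_j)^{-1}$, which determines $e$ up to finitely many signs. So along a convergent sequence of parameters, a subsequence of the sections converges uniformly on the boundary, and hence on the disk.

Thus $\phi$ has a cyclic vector everywhere at the end of the path. If the bundle split there, the resultant of the two characteristic polynomials would have no zeros, and so its winding number on the boundary would be zero. Follow the two sets of boundary eigenvalues back along the path. The winding number does not change. At the start it is positive, since all eigenvalues meet at $z=0$. This is a contradiction.

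If $l>0$, then $n_x=2$ and $P=y^2-q$ with $q(0)=0$. With respect to the two isotropic line subbundles, the trace-free part of $\phi$ is off-diagonal. Its entries are $z^l$ and $z^lq$. Their numbers of zeros are different and remain constant along the path. For an orthogonal sum they would be equal.
\end{proof}

On the disk $|z|\le r_0\le\frac12$, with the metric $H_t(k_Q)$, define for $1$-forms $\xi$ and $2$-forms $e$
\[
\|\xi\|_Y=(\log t)^{1/2}\|\xi\|_{L^2}+t^{-1}\|\xi\|_{L^\infty},\qquad\|e\|_X=(\log t)\|e\|_{L^1}+t^{-2}\|e\|_{L^\infty}.
\]

\begin{prop}\label{prop:nosplit}
There is $c>0$ such that, for large $t$, every smooth self-adjoint $Q$-symmetric projection $\Theta\neq0,1$ of $E_x$ over this disk satisfies $\|D''\Theta\|_Y\ge c$.
\end{prop}

\begin{proof}
Let $Y$ be the space of continuous $\End E_x$-valued $1$-forms with symmetric $(1,0)$-part and skew $(0,1)$-part. Let $X$ be the space of continuous symmetric $2$-forms. Then $\|[\xi,\xi']\|_X\lesssim\|\xi\|_Y\|\xi'\|_Y$.

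For $e\in X$, solve $D''D'\gamma=e$ with zero boundary values, and put $Re=D'\gamma\in Y$. By (S3), $|\gamma|$ is bounded by the Green potential of $|e|$. Splitting the integral at distance $t^{-2}$ gives $\|\gamma\|_{L^\infty}\lesssim\|e\|_X$. Integration by parts and the gradient estimate at scale $1/t$ give
\[
\|Re\|_{L^2}^2\lesssim\|\gamma\|_{L^\infty}\|e\|_{L^1},\qquad\|Re\|_{L^\infty}\lesssim t\|\gamma\|_{L^\infty}+t^{-1}\|e\|_{L^\infty}.
\]
So $R:X\to Y$ is a right inverse of $D''$, bounded uniformly in $t$.

Suppose $\|D''\Theta\|_Y$ is small. Write $D''=D''_0+B$, with $D_0''$ block diagonal for $\Theta$ and $B=(1-2\Theta)D''\Theta$. Then $(D_0'')^2=-B\wedge B$. For block diagonal $e\in X$ and $\xi=(Re)_{\rm diag}$,
\[
(D_0''+\xi)^2=e-B\wedge B-[B,Re]_{\rm diag}+\xi\wedge\xi.
\]
The contraction principle gives a small $e$ for which this vanishes. Then $\xi_1=\xi-B$ is small in $Y$, and $D''+\xi_1$ is a symmetric Higgs bundle that splits.

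The Kuranishi map $\mathcal K(\xi)=\xi+R(\xi\wedge\xi)$ is invertible on a ball of uniform radius in $Y$, and $D''\mathcal K(\xi)=D''\xi+\xi\wedge\xi$. So $\xi_s=\mathcal K^{-1}(s\mathcal K(\xi_1))$, $0\le s\le1$, gives a path of symmetric Higgs bundles from $D''$ to $D''+\xi_1$. Since $|\xi_s|/t$ is small, the eigenvalues stay distinct on $|z|=r_0$. This contradicts Lemma \ref{lem:rigid}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:rates}(c)]
Suppose $\beta_x=0$ and $\|v\|\log t\to0$ along a sequence. The right side of \eqref{eq:flux} is then $o(1/\log t)$. Therefore $\int_{|z|<\rho}|D''\gamma|^2=o(1/\log t)$, and $U=u+o(1)$ on $\rho\le|z|\le\frac12$.

The values $u(0)$ on the branches of $E_x$ are not all equal. Choose a smooth function $\chi$ on $\R$ that is $1$ near the largest value and $0$ near the others. Choose $r_0$ so that, on $|z|\le r_0$, the function $u$ stays well inside these neighborhoods.

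Let $\gamma'$ be the $Q$-symmetric part of $\gamma$. It is self-adjoint, $|D''\gamma'|\le|D''\gamma|$, and $\gamma'=U+O(t^{-\infty})$ for $\rho\le|z|\le r_0$. On $|z|<\rho$, the gradient of each eigenvalue of $\gamma'$ is $O(t)$ pointwise and $o((\log t)^{-1/2})$ in $L^2$. Its oscillation there is bounded by a multiple of the convolution of this gradient with $1/|z|$. Splitting the integral at distance $t^{-2}$ shows that the oscillation is $o(1)$.

Hence $\Theta=\chi(\gamma')$ is a nontrivial self-adjoint symmetric projection on $|z|\le r_0$. The resolvent formula gives $|D''\Theta|\lesssim|D''\gamma'|$. Outside $|z|<\rho$, $\Theta$ is within $O(t^{-\infty})$ in $C^1$ of a sum of eigenprojections. So $\|D''\Theta\|^2_{L^2}=o(1/\log t)$. By (S4), $|\nabla D''\Theta|\lesssim t^2$, and therefore $|D''\Theta|=o(t)$. Thus $\|D''\Theta\|_Y\to0$, contradicting Proposition \ref{prop:nosplit}.
\end{proof}

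\begin{cor}\label{cor:fiber}
Let $\Sigma$ be irreducible. The metrics $h_t$ converge exponentially for every Higgs bundle in the fiber if and only if $\Sigma$ is smooth. They converge at least polynomially for every Higgs bundle in the fiber if and only if all singularities of $\Sigma$ are unibranch.
\end{cor}

\begin{proof}
The conditions are sufficient by the Main Theorem and Theorem \ref{thm:sheaves}(a). For necessity, take a line bundle in the fiber \cite{BNR}. If $\Sigma$ is singular, Theorem \ref{thm:sheaves}(b) applies to it. If some $x$ has several branches, reglue by $e^{\tau f}$ with $f$ constant on each branch. This changes $u$ by $2\re(\tau f)$, so we can arrange $\beta_x=0$ and apply Theorem \ref{thm:rates}(c).
\end{proof}

\subsection{The polynomial exponent}

We prove (d) by rescaling each summand to a small perturbation of a rotationally symmetric one. We write $O^*$ for bounds that hold up to a power of $\log t$.

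Fix an equivalued summand, drop the index $x$, and discard $\lambda_0$, which does not affect \eqref{eq:Hit}. The roots of $P$ are $y_i=\kappa_iz^{m'}+\cdots$, with distinct $\kappa_i$ and $m'=m-l$. Put
\[
T=(\log t)^2,\qquad\rho=(T/t)^{1/(1+m)}.
\]
This $\rho$ is a decoupling radius, since Lemma \ref{lem:dec} applies with $\kappa\lesssim1$ and $d\gtrsim T$.

Let $q$ be a common multiple of the ramification indices. Substitute $z=\sigma^q\zeta$ and $y=\sigma^{qm'}\eta$, where $\sigma^q=\rho$. The disk $|z|\le\rho$ becomes the unit disk, with Higgs field $T\zeta^l\eta\,d\zeta$ on $\cO[\eta]/(P_\sigma)$. The monic polynomial $P_\sigma$ is holomorphic in $\sigma$ near $0$, and $P_0=\prod(\eta-\kappa_i\zeta^{m'})$ is reduced and weighted homogeneous. We now treat $\sigma$ as a free complex parameter, keeping $T$ and $\rho$ fixed. The branches $\zeta=\omega^K$ and their boundary $\Gamma'$ do not depend on $\sigma$. Rotating them multiplies $\sigma$, the Higgs field and $Q$ by phases.

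For a real function $\mathbf U\in C^{2,1/2}(\Gamma')$, let $H(\sigma,\mathbf U)$ be the solution with boundary values $k_Qe^{\mathbf U}$. The polar part of $\alpha(k_Q,H(\sigma,\mathbf U))$ is $\partial\bigl(a\log|\zeta|+\sum\re(\hat c_j\omega^{-j})\bigr)$, and $a$ is real by the argument for \eqref{eq:Jalpha}. Define a function on $\Gamma'$ by
\[
\Lambda(\sigma,\mathbf U)=a\log\rho+\textstyle\sum\re(\hat c_j\omega^{-j}).
\]
It lies in a fixed finite-dimensional space. The map $\Lambda$ is equivariant under rotations, and $\Lambda(\sigma,0)=0$ by \eqref{eq:sym}. Let $\mathcal H_j$, $j\in\frac1q\mathbb Z_{\ge0}$, be the space of functions $f+\bar f$ on $\Gamma'$, where $f$ is holomorphic on the branches and homogeneous of degree $j$ in $\zeta$.

\begin{lem}\label{lem:Lambda}
The map $\Lambda$ is smooth for $|\sigma|+\|\mathbf U\|<T^{-N}$, and each of its derivatives is $O^*(1)$. The operator $A=-D_{\mathbf U}\Lambda(0,0)$ preserves each $\mathcal H_j$, and $\langle AW,W\rangle_{L^2}\ge0$. If $W=f+\bar f\in\mathcal H_j$ is fixed, with $j>0$ and $f\notin\cO[\eta]/(P_0)$, then $\langle AW,W\rangle\gtrsim T^{-N}$.
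\end{lem}

\begin{proof}
For $\sigma=0$, let $H_0$ be the solution on $|\zeta|\le2$ with boundary values $k_Q$. By the remark after Proposition \ref{prop:growth} and by (S4), the matrices $H_0^{\pm1}$ and their derivatives are $O^*(1)$ on the unit disk. On the unit circle $H_0$ is within $O(e^{-cT})$ of $k_Q$, with derivatives. By (S3), the linearized Dirichlet problem at $H_0$ has an inverse that is bounded in the supremum norm. By Schauder estimates this inverse is $O^*(1)$ in H\"older norms. The equation and the boundary values are smooth in $(\sigma,\mathbf U,H)$, with derivatives $O^*(1)$ on a ball of radius $T^{-N}$. The first claim follows from the implicit function theorem, since $a$ and $\hat c_j$ are contour integrals over $|\zeta|=\frac12$.

Equivariance shows that $A$ preserves $\mathcal H_j$. Let $\gamma_f$ be the Jacobi field for $H(0,0)$ with boundary values $f$. The variation of $\alpha$ in the direction $W$ is the diagonal part of $\partial_h(\gamma_f+\gamma_f^\dagger)$.

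Suppose $j>0$. The diagonal part of $\partial_h\gamma_f$ is holomorphic off the origin and has rotation weight $j$, so it has no pole. That of $\partial_h\gamma_f^\dagger$ has weight $-j$, so it equals $df'$ with $f'$ homogeneous of degree $-j$. Thus $AW=-(f'+\bar f')$. By \eqref{eq:Stokes}, $2i\|D''\gamma_f\|^2=\oint f\,df'=-ij\int ff'\,d\theta$. Hence
\[
\langle AW,W\rangle=\tfrac4j\|D''\gamma_f\|^2.
\]
For $j=0$ we take $f$ real, and the same computation gives $\langle AW,W\rangle=16|\log\rho|\,\|D''\gamma_f\|^2$.

Finally, if $f\notin\cO[\eta]/(P_0)$, then the matrix of $f$ has a pole. So there is a fixed polynomial matrix $\psi$ with $\oint\tr(f\psi)\,d\zeta\ne0$. This integral equals $\int\tr(\db\gamma_f\wedge\psi\,d\zeta)$, which is at most $O^*(1)\|D''\gamma_f\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}(d)]
By (b), $\|v\|\lesssim t^{-c}$. On a summand with $\beta_x=\infty$ we have $u=0$, so \eqref{eq:flux} shows that the coefficients $a,c_j$ of $v$ are $o(\|v\|)+O(t^{-\infty})$.

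Take a summand with $\beta=\beta_x<\infty$, and restrict $U$ to $\Gamma'$, that is, to $|z|=\rho$. By \eqref{eq:flux}, $U^\reg$ and $U^\sing$ are $O(t^{-c})$ there. By Lemma \ref{lem:flux}, (S2) and (S4),
\[
U^\sing=\Lambda(\sigma,U^\reg+U^\sing)+O(t^{-\infty}).
\]
Since $A$ is nonnegative of finite rank, $1+A$ has an inverse that is $O^*(1)$. By the inverse function theorem, we can solve this relation as $U^\sing=\Lambda'(\sigma,U^\reg)+O(t^{-\infty})$. The map $\Lambda'$ is again equivariant, has derivatives $O^*(1)$, and vanishes when $U^\reg=0$. On $\Gamma'$ we have $U^\reg=u+v^\reg$ with $u=O(\rho^\beta)$. Therefore
\begin{equation}\label{eq:S}
U^\sing=S(\sigma)(u+v^\reg)+O^*(\rho^{2\beta}+\|v\|^2),
\end{equation}
where $S(\sigma)$ is linear. Here $S(0)=-A(1+A)^{-1}$ has $L^2$-norm at most $1$, and $S(\sigma)=S(0)+O^*(\rho^{1/q})$.

By equivariance, a Taylor coefficient of $S$ of total degree $i$ in $(\sigma,\bar\sigma)$ shifts angular frequencies by at most $i/q$. The function $u$ contains only frequencies at least $\beta$. So for $j\le\beta$, the $\mathcal H_j$-component of $S(\sigma)u$ is $O^*(\rho^{\beta-j}\rho^\beta)$.

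Let $s_j$ be the $\mathcal H_j$-component of $U^\sing$. The coefficients of $v^\sing$ of degree $-j$ in $z$ have size $\rho^j|s_j|$ for $j>0$, and $|a|\asymp|s_0|/\log t$. By \eqref{eq:S},
\[
|s_0|\le O(\|v\|)+O^*(\rho^{2\beta}),\qquad\rho^j|s_j|\le O^*(\rho^j\|v\|+\rho^{2\beta})\quad(j>0).
\]
So all these coefficients are $o(\|v\|)+O^*(\rho^{2\beta})$. Summing over the summands gives $\|v\|=O^*(t^{-\nu})$.

For the lower bound, take a summand that attains the minimum $\nu$, so that $\|v\|=O^*(\rho^{2\beta})$. Then $U^\reg=\rho^\beta W+O(\rho^{\beta+c})$, where $W=f+\bar f\in\mathcal H_\beta$ is the leading term of $u$. Suppose $f\in\cO[\eta]/(P_0)$. Then $f=G(\zeta,\eta)$ for a weighted homogeneous polynomial $G$, and $u-2\re G(z,y)$ has order greater than $\beta$. This contradicts the definition of $\beta$.

So Lemma \ref{lem:Lambda} applies, and $\|S(0)W\|\ge\|AW\|/\|1+A\|\gtrsim(\log t)^{-N}$. By \eqref{eq:S}, $|s_\beta|\gtrsim\rho^\beta(\log t)^{-N}$. Hence $\|v\|\gtrsim\rho^\beta|s_\beta|\gtrsim t^{-\nu}(\log t)^{-N}$.
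\end{proof}

\begin{rem}
For a line bundle at a singularity $y^2=z^{2k+1}$, we have $m_x=k+\frac12$, and the finite values of $\beta_x$ are $\frac12,\frac32,\dots,k-\frac12$. The possible exponents are $2(2i-1)/(2k+3)$ for $1\le i\le k$. In rank two every summand is equivalued. So for irreducible $\Sigma$, parts (a), (c) and (d) of Theorem \ref{thm:rates} exhaust all cases, and convergence is exponential if and only if every $\beta_x=\infty$.
\end{rem}

\end{document}
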